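\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\en}{{\mathrm{en}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\CH}{{\mathcal{H}}}
\newcommand{\CM}{{\mathcal{M}}}
\newcommand{\CO}{{\mathcal{O}}}
\newcommand{\BC}{{\mathbf{C}}}
\newcommand{\BF}{{\mathbf{F}}}
\newcommand{\BN}{{\mathbf{N}}}
\newcommand{\BR}{{\mathbf{R}}}
\newcommand{\BZ}{{\mathbf{Z}}}
\newcommand{\Gsl}{{\mathfrak{sl}}}

\begin{document}
\title{The slice-Bennequin inequality for Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Kronheimer and Mrowka \cite{KrMr} proved Milnor's conjecture on the unknotting
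number of torus knots, and Rudolph \cite{Ru} deduced from their work that
Bennequin's inequality \cite{Ben} holds for surfaces in the $4$-ball.
Combinatorial proofs came with Rasmussen's invariant \cite{Ra,Pl,Sh}. Both
results can be stated in terms of braid groups alone. They then make sense for
any Artin group, although there is in general no link and no $4$-manifold
behind them. We prove them for all Artin groups of finite rank.

The inequality takes the following form. Write an element of a standard
parabolic subgroup as a product of conjugates of generators of the ambient
group and of their inverses. If the corresponding roots span $d$ dimensions
modulo the roots of the subgroup, then at least $d$ factors are inverses. It
follows that quasipositivity can be tested inside a parabolic subgroup, a
theorem of Orevkov for classical braids \cite{Or1}, \cite[Remark 1.7]{Or3}.
Orevkov has also studied quasipositivity in Artin groups of spherical type
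\cite{Or2}, but we know of no earlier statement, proved or conjectural, of
the inequality or of Milnor's formula for general Artin groups.

The proof uses a trace on Rouquier's $2$-braid groups \cite{Rou1}. For finite
Coxeter groups, Rouquier \cite{Rou2} has shown that Hochschild homology,
applied termwise, is such a trace and is compatible with Markov moves. We need
a deformation of it, of the kind that leads in type $A$ to $\Gsl_N$-homology
\cite{KhRo,We,Be} and to genus bounds \cite{Lee,Go,Lo,Wu}. This requires an
invariant polynomial with an isolated singularity and of degree greater than
$2$, and infinite Coxeter groups typically have none in characteristic zero.
We work instead over a finite field $\BF_q$, where the $\Gsl_q$-potential
$\sum x_i^{q+1}$ is fixed by the whole orthogonal group.

Section \ref{se:braids} sets up $2$-braid groups over finite fields. In
Section \ref{se:main}, we state the properties of a numerical invariant of
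braids and we deduce the inequalities. The invariant is constructed in Section
\ref{se:proofs}.

\section{Notations}
Let $P$ be a commutative algebra over a field $k$ and let
$P^\en=P\otimes_k P$. Given $P$-bimodules $X$ and $Y$, we write $XY$ for
$X\otimes_PY$ and $\langle X\rangle$ for the quotient of $X$ by the elements
$ax-xa$, with $a\in P$ and $x\in X$. We identify $\langle XY\rangle$ with
$\langle YX\rangle$. An element of $P$ acts \emph{in the middle} of $XY$
through the right action on $X$.

Let $\lambda$ be an indeterminate. Tensor products of $k[\lambda]$-modules are
taken over $k[\lambda]$ as well. We denote by
$\val:k[\lambda]\to\BN\cup\{\infty\}$ the $\lambda$-adic valuation.

A \emph{quadratic space} is a finite-dimensional vector space with a
non-degenerate symmetric bilinear form, and $\perp$ denotes the orthogonal
direct sum. All Coxeter systems have finite rank.

\section{$2$-braid groups}
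\label{se:braids}
\subsection{Artin groups}
Let $(W,S)$ be a Coxeter system. Its \emph{labels} are the orders
$m_{st}\in\{2,3,\ldots,\infty\}$ of the products $st$, for $s\ne t$. Let
$V=\bigoplus_{s\in S}\BR\alpha_s$ be the geometric representation, with
$(\alpha_s,\alpha_s)=1$ and $(\alpha_s,\alpha_t)=-\cos(\pi/m_{st})$.

The Artin group $B_S$ has generators $\sigma_s$, for $s\in S$, and relations
$\sigma_s\sigma_t\sigma_s\cdots=\sigma_t\sigma_s\sigma_t\cdots$, with $m_{st}$
factors on each side, whenever $m_{st}$ is finite. We write $b\mapsto\bar b$
for the projection to $W$ and $l:B_S\to\BZ$ for the exponent sum. A subset $I$
of $S$ determines parabolic subgroups $W_I\subset W$ and $B_I\subset B_S$, and
a subspace $V_I=\bigoplus_{s\in I}\BR\alpha_s$.

A \emph{band} is an element $r=\gamma\sigma_s\gamma^{-1}$, with
$\gamma\in B_S$ and $s\in S$. Its \emph{root} is
$\alpha_r=\bar\gamma(\alpha_s)$. This is a root of the reflection $\bar r$,
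hence it is well defined up to sign. An element of $B_S$ is
\emph{quasipositive} if it is a product of bands.

\subsection{Realizations}
Fix a finite set $\CM$ of labels and let $\CO$ be the subring of $\BR$
generated by $\frac12$ and the $\cos(\pi/m)$, for $m\in\CM$. Let $k$ be a field
with a morphism $\CO\to k$ and let $(W,S)$ be a Coxeter system with labels in
$\CM$. Roots have coordinates in $\CO$, so they define elements of
$V_k=\bigoplus_{s\in S}k\alpha_s$. The latter space inherits a bilinear form.

A \emph{realization} of $(W,S)$ is a quadratic space $U$ over $k$ with an
injective isometry $V_k\to U$. For example, one can take $U=V_k\oplus V_k^*$,
with $V_k^*$ isotropic and paired canonically with $V_k$. We let $s\in S$ act
on $U$ by $s(x)=x-2(x,\alpha_s)\alpha_s$ and we put $P=\Sym(U)$.

\subsection{Rouquier complexes}
Let $\theta_s=P\otimes_{P^s}P$. Let $\mu:\theta_s\to P$ be the multiplication
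and let $\eta:P\to\theta_s$ be the morphism of bimodules with
$\eta(1)=\alpha_s\otimes1+1\otimes\alpha_s$. Consider the complexes
$$F_s=(\theta_s\xrightarrow{\mu}P)\quad\text{and}\quad
F_s^{-1}=(P\xrightarrow{\eta}\theta_s),$$
both with $\theta_s$ in degree $0$. Internal gradings will play no role.

\begin{defi}
The field $k$ is \emph{admissible} for $\CM$ if it is finite and if, for every
realization of every Coxeter system with labels in $\CM$,
\begin{itemize}
\item the reflections above define an action of $W$ on $U$
\item up to homotopy equivalence, $F_s^{-1}$ is inverse to $F_s$ and the $F_s$
satisfy the defining relations of $B_S$.
\end{itemize}
\end{defi}

\begin{lemma}
\label{le:admissible}
Given a non-zero $a\in\CO$, there is an admissible field in which the image of
$a$ is non-zero.
\end{lemma}

\begin{proof}
The required homotopy equivalences exist over $\BC$ for the geometric
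representation of a finite Coxeter group \cite[\S 9]{Rou1}. Choose them, with
inverses and homotopies, for the group of rank $1$ and for the dihedral groups
with finite label in $\CM$. The bimodules involved are free left modules of
finite rank and are defined over $\CO$, so these data involve finitely many
complex numbers. Let $\CO'$ be the ring generated by these numbers, by $\CO$,
by $a^{-1}$, and by the $\sin(\pi/m)^{-2}$ for $m\in\CM$ finite. It is a
finitely generated ring, hence its quotient $k$ by a maximal ideal is a finite
field. The data specialize to $k$.

Consider now a realization $U$ over $k$, and let $L$ be either $k\alpha_s$, or
$k\alpha_s+k\alpha_t$ with $m_{st}$ finite. The form on $L$ is non-degenerate,
so $U=L\perp L'$ and the corresponding reflections fix $L'$. The relations for
$U$ follow from those for $L$ by tensoring with $\Sym(L')$.
\end{proof}

Assume from now on that $k$ is admissible. Its order $q$ is odd. A word in the
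$\sigma_s^{\pm1}$ representing $b\in B_S$ gives a product $F_b$ of complexes
$F_s^{\pm1}$, whose homotopy type depends only on $b$. The terms of $F_b$ are
direct sums of \emph{Bott--Samelson bimodules}
$\theta_{s_1}\cdots\theta_{s_j}$. Such a bimodule is called \emph{proper} if
$j>0$. Exactly one summand of $F_b$ is not proper: it is a copy of $P$, in
degree $l(b)$.

The element $\alpha_s\otimes1+1\otimes\alpha_s$ acts as $\eta\mu$ on $\theta_s$
and as $\mu\eta$ on $P$, so it is null-homotopic on $F_s^{\pm1}$. Elements of
$\alpha_s^\perp$ act in the same way on both sides of $F_s^{\pm1}$. By
induction on the length of a word, we obtain for $x\in U$ a homotopy
\begin{equation}
\label{eq:slide}
(\text{left action of }\bar b(x))\sim(\text{right action of }x)
\quad\text{on }F_b.
\end{equation}

\section{Bennequin inequalities}
\label{se:main}
\subsection{Main Theorem}
The following result is proved in Section \ref{se:proofs}.

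\begin{thm}
\label{th:main}
Let $k$ be an admissible field for $\CM$. One can attach to each Coxeter system
$(W,S)$ with labels in $\CM$ a map $\nu:B_S\to\BN$, with the following
properties.
\begin{enumerate}
\item We have $\nu(1)=0$, and $\nu$ is constant on conjugacy classes.
\item Given $I\subset S$, the restriction of $\nu$ to $B_I$ is the map attached
to $(W_I,I)$.
\item Let $b\in B_I$ and $c\in B_S$ with
$b=r_1^{\eps_1}\cdots r_p^{\eps_p}c$, where the $r_i$ are bands of $B_S$ and
$\eps_i=\pm1$. Let $n_-$ be the number of $i$ with $\eps_i=-1$ and let $d_k$ be
the dimension of the span of the $\alpha_{r_i}$ in
$V_k/\bigoplus_{s\in I}k\alpha_s$. Then
$$\nu(b)+d_k\le\nu(c)+n_-.$$
\end{enumerate}
\end{thm}

\subsection{Products of bands}
We obtain first the slice-Bennequin inequality.

\begin{thm}
\label{th:Bennequin}
Let $(W,S)$ be a Coxeter system, $I\subset S$ and $b\in B_I$. Suppose
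$b=r_1^{\eps_1}\cdots r_p^{\eps_p}$, where the $r_i$ are bands of $B_S$ and
$\eps_i=\pm1$. Let $d$ be the dimension of the span of the $\alpha_{r_i}$ in
$V/V_I$. Then at least $d$ of the $\eps_i$ are equal to $-1$. Equivalently,
$$p\ge l(b)+2d.$$
\end{thm}

\begin{proof}
Let $\CM$ be the set of labels of $(W,S)$. The matrix of coordinates of the
$\alpha_{r_i}$ in $V/V_I$ has a non-zero $d\times d$ minor $a\in\CO$. For a
field provided by Lemma \ref{le:admissible}, we have $d_k=d$. Apply Theorem
\ref{th:main} with $c=1$, and note that $l(b)=p-2n_-$.
\end{proof}

The bound is attained for every quasipositive $b\in B_I$ and every
$d\le|S\setminus I|$: append $\sigma_s\sigma_s^{-1}$ for $d$ distinct elements
$s\notin I$.

\begin{cor}
\label{co:parabolic}
Let $b\in B_I$. If $b=r_1\cdots r_p$ is a product of bands of $B_S$, then
$\bar r_i\in W_I$ for all $i$, and $b$ is a product of $p$ bands of $B_I$. In
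particular, $b$ is quasipositive in $B_S$ if and only if it is quasipositive in
$B_I$.
\end{cor}

\begin{proof}
By Theorem \ref{th:Bennequin}, the roots $\alpha_{r_i}$ are in $V_I$, hence the
reflections $\bar r_i$ are in $W_I$.

We use next a retraction due to Charney, Paris and Blufstein \cite{ChPa},
\cite[Proposition 2.3]{BlPa}. Consider the graph with vertex set
$W_I\backslash W$ and an edge $W_Iw\to W_Iws$ for each coset and each $s\in S$.
Taking $w$ of minimal length in its coset, mark that edge with $\sigma_t$ if
$wsw^{-1}=t\in I$, and with $1$ otherwise. A word in the $\sigma_s^{\pm1}$
defines a path starting at $W_I$, where inverse letters traverse edges
backwards. The product of the marks along the path, inverted for the inverse
letters, depends only on the element of $B_S$. This defines a map
$\rho:B_S\to B_I$, which is the identity on $B_I$.

Let $r=\gamma\sigma_s\gamma^{-1}$ with $\bar r\in W_I$ and let $w$ be minimal
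in $W_I\bar\gamma$. We have $ws=tw$ with $t\in W_I$, and $t\in I$ since the
length of $tw$ is the sum of the lengths of $t$ and $w$. So, the path of $r$ is
closed and $\rho(r)=\rho(\gamma)\sigma_t\rho(\gamma)^{-1}$. It follows that
$b=\rho(b)=\rho(r_1)\cdots\rho(r_p)$ is a product of bands of $B_I$.
\end{proof}

\begin{cor}
Let $T\subset S$. Suppose $c\in B_S$ is represented by a word that contains
$\sigma_t^{-1}$ but not $\sigma_t$, for each $t\in T$. Then every expression of
$c$ as a product of bands and inverses of bands has at least $|T|$ inverses.
\end{cor}

\begin{proof}
Let $I=S\setminus T$. Deleting the letters $\sigma_t^{-1}$ with $t\in T$ gives
an element $b\in B_I$. We have $b=r_1\cdots r_jc$, where the $r_i$ are
conjugates under $B_I$ of the $\sigma_t$ with $t\in T$, and each $t$ occurs.
The roots of the $r_i$ span $V/V_I$, and Theorem \ref{th:Bennequin} applies.
\end{proof}

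\subsection{Markov moves and unknotting numbers}
Consider pairs $(S,b)$ with $b\in B_S$, taken up to isomorphism of Coxeter
systems. A \emph{Markov move} replaces $b$ by a conjugate, or replaces
$(S\setminus s,b)$ by $(S,b\sigma_s^{\pm1})$, or is the inverse of such an
operation. The labels $m_{st}$ are arbitrary. A \emph{crossing change} replaces
$b$ by $r^{\pm2}b$, where $r$ is a band. This amounts to inverting a letter in
some word for $b$.

\begin{prop}
\label{pr:Rasmussen}
In the setting of Theorem \ref{th:main}, the integer
$$\mathbf{s}(S,b)=l(b)-|S|+2\nu(b)$$
is invariant under Markov moves, and it changes by $\pm1$ when $b$ is
multiplied by a band. It is at least $l(b)-|S|$, with equality if $b$ is
quasipositive.
\end{prop}

\begin{proof}
Let $r$ be a band. Theorem \ref{th:main}(3) with $I=S$ gives
$$\nu(rb)\le\nu(b)\le\nu(rb)+1,$$
and this implies all assertions except the invariance under stabilization. Let
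$b\in B_I$, with $I=S\setminus s$. The equalities
$b=\sigma_s^{-1}(\sigma_sb)$ and $b=\sigma_s(\sigma_s^{-1}b)$ have $d_k=1$, so
$\nu(b)\le\nu(\sigma_sb)$ and $\nu(b)+1\le\nu(\sigma_s^{-1}b)$. The opposite
inequalities have just been noted. Therefore $\nu(b\sigma_s)=\nu(b)$ and
$\nu(b\sigma_s^{-1})=\nu(b)+1$, as needed.
\end{proof}

\begin{thm}
\label{th:Markov}
Suppose $(S,b)$ can be transformed into $(S',b')$ by Markov moves and $u$
crossing changes, and suppose $b'$ is quasipositive. Then
$$l(b)-|S|\le l(b')-|S'|+2u.$$
\end{thm}

\begin{proof}
Only finitely many labels occur in the sequence of moves. Choose a field
admissible for them and apply Proposition \ref{pr:Rasmussen}.
\end{proof}

For $u=0$, this says that a quasipositive element maximizes $l(b)-|S|$ in its
Markov class. Define the \emph{unknotting number} $u(S,b)\in\BN\cup\{\infty\}$
as the least number of crossing changes which, together with Markov moves,
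transform $(S,b)$ into $(\emptyset,1)$. By Theorem \ref{th:Markov}, it is at
least $\frac12(l(b)-|S|)$. We arrive at Milnor's formula.

\begin{cor}
\label{co:Milnor}
Assume $W$ is finite. Let $b$ be a product of generators $\sigma_s$ such that
$\bar b$ is conjugate to a Coxeter element. Then
$$u(S,b)=\tfrac12\bigl(l(b)-|S|\bigr).$$
\end{cor}

\begin{proof}
It remains to find an unknotting sequence. If a positive word for $b$ is not
reduced in $W$, then by Tits' solution of the word problem, braid relations
transform it into a word containing some $\sigma_s^2$. One crossing change
deletes that square, and we conclude by induction on $l(b)$.

Suppose the word is reduced. By \cite[Theorem 3.2.9]{GePf}, one can pass from
$\bar b$ to an element of minimal length in its conjugacy class by steps
$w\mapsto sws$ that do not increase the length. If $sws\ne w$, then $w$ has a
reduced expression that starts or ends with $s$, so the step lifts to a cyclic
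rotation of a positive word. We reach in this way a conjugate of $b$ given
either by a non-reduced positive word, or by a reduced word for an element of
minimal length. A Coxeter element fixes no non-zero vector of $V$, so in the
second case every generator occurs, and it occurs exactly once. Markov moves
then lead to $(\emptyset,1)$.
\end{proof}

Let, for example, $W$ be an irreducible Weyl group, $c$ a product of all the
$\sigma_s$, and $j>0$ prime to the Coxeter number. The characters of $W$ are
rational, so $\bar c^{\,j}$ is conjugate to $\bar c$, and
$u(S,c^j)=\frac12(j-1)|S|$.

\subsection{Classical braids}
In type $A_{n-1}$, the closure of $c^j$ is the $(n,j)$-torus knot and the last
formula gives Milnor's value $\frac12(n-1)(j-1)$.

Consider now Theorem \ref{th:Bennequin} for the inclusion of the braid group on
$n$ strands in the braid group on $n+e$ strands. A product of $p$ bands and
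inverses of bands equal to $b$ describes a surface in the $4$-ball with $n+e$
sheets and $p$ branch points. It is bounded by the closure of $b$ together with
a split unlink with $e$ components. We have $d=e$ precisely when every
component of the surface contains one of the first $n$ sheets. Capping off the
unlink then gives a surface $\Sigma$ with no closed component and with
$\chi(\Sigma)=n+2e-p$. The theorem reads
$$l(b)-n\le-\chi(\Sigma),$$
which is Rudolph's inequality. Hughes \cite{Hu} has shown that any oriented
surface bounded by a closed braid can be braided, once caps are allowed.

\section{Proofs}
\label{se:proofs}
We fix an admissible field $k=\BF_q$ and a realization $U$ of $(W,S)$.

\subsection{Matrix factorizations}
\subsubsection{The potential}
Given dual bases $(x_i)$ and $(x_i^*)$ of $U$, we put
$$\omega=\omega_U=\sum_i\Bigl(x_i^q-\frac{\lambda}{2}x_i\Bigr)x_i^*
\in P[\lambda].$$
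The map $U\to P$, $x\mapsto x^q$, is $k$-linear. So, $\omega$ does not depend
on the basis and it is fixed by the orthogonal group of $U$, hence by $W$.
These invariants are classical \cite{CaKr}. We have
$\omega_{U\perp U'}=\omega_U+\omega_{U'}$. If the basis is orthogonal, then,
since $q+1=1$ in $k$,
\begin{equation}
\label{eq:dw}
\frac{\partial\omega}{\partial x_i}=\frac{x_i^q-\lambda x_i}{(x_i,x_i)}.
\end{equation}

Let $s\in S$ and put $h_s=\alpha_s^{q-1}-\lambda$. We have
$P^s=k[\alpha_s^2]\otimes\Sym(\alpha_s^\perp)$ and
$\omega=\alpha_s^{q+1}-\frac\lambda2\alpha_s^2+\omega_{\alpha_s^\perp}$.
Differentiating in the polynomial ring $P^s[\lambda]$, we find
\begin{equation}
\label{eq:dws}
\frac{\partial\omega}{\partial(\alpha_s^2)}=\frac12h_s.
\end{equation}

\subsubsection{The trace}
Let $x_1,\ldots,x_n$ be a basis of $U$ and
$\delta_i=x_i\otimes1-1\otimes x_i$. Choose $v_i\in P^\en[\lambda]$ with
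$\sum v_i\delta_i=\omega\otimes1-1\otimes\omega$. The corresponding
\emph{Koszul factorization} \cite{KhRo} is
$$K=P^\en[\lambda]\otimes\Lambda(e_1,\ldots,e_n),\qquad
D=\sum_i\Bigl(\delta_i\frac{\partial}{\partial e_i}+v_ie_i\Bigr).$$
We have $D^2=\omega\otimes1-1\otimes\omega$.

Let $M$ be a Bott--Samelson bimodule. Invariants of $W$ act in the same way on
both sides of $M$, so $D^2=0$ on $\langle KM\rangle$. We denote by
$H(M)=H_K(M)$ the cohomology of $\langle KM\rangle$. It is functorial for
morphisms of bimodules and we extend it to direct sums. The left action of $P$
on $M$ makes it into a $P[\lambda]$-module.

Given two Bott--Samelson bimodules $M$ and $N$, the bimodule
\begin{equation}
\label{eq:free}
X=NKM=N\otimes_kM\otimes_k\Lambda(e_1,\ldots,e_n)[\lambda]
\end{equation}
is free of finite rank over $P^\en[\lambda]$, and
$D^2=\omega\otimes1-1\otimes\omega$ on $X$. The next two lemmas are variants of
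standard properties of matrix factorizations.

\begin{lemma}
\label{le:trace}
Let $K$ and $K'$ be Koszul factorizations. There is a $k[\lambda]$-linear
isomorphism $H_K(MN)\simeq H_{K'}(NM)$, functorial in $M$ and $N$.
\end{lemma}

\begin{proof}
The augmentation $K'\to P[\lambda]$, which is the multiplication map in
exterior degree $0$ and vanishes in positive degrees, gives a morphism of
$\BZ/2$-graded complexes
$$\langle KMK'N\rangle=\langle XK'\rangle\to\langle X\rangle=
\langle KMN\rangle.$$
Grade its cone by the exterior degree in $K'$, with $\langle X\rangle$ in
degree $-1$. The differential is a sum $d=d_{-1}+d_0+d_1$ of homogeneous maps.
The map $d_{-1}$ comes from the augmented Koszul resolution of $P[\lambda]$, so
it is exact because $X$ is free. The lowest component of a cycle for $d$ is
therefore of the form $d_{-1}(y)$, and subtracting $d(y)$ raises the lowest
degree. The grading is bounded, hence the cone is acyclic. By symmetry,
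$\langle KMK'N\rangle\to\langle K'NM\rangle$ is a quasi-isomorphism as well.
\end{proof}

Taking $N=P$, we see that $H$ is independent of $K$. Multiplications by
elements of $P$ are endomorphisms of bimodules, so the isomorphisms
$H_K(M)\simeq H_{K'}(M)$ are $P[\lambda]$-linear.

\begin{lemma}
\label{le:kill}
\begin{enumerate}
\item Given $x\in U$, the action of $x^q-\lambda x$ in the middle of $MN$
induces $0$ on $H(MN)$.
\item The action of $h_s$ between $M$ and $\theta_s$ induces $0$ on
$H(M\theta_sN)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q=P$ in the first case and $Q=P^s$ in the second. The cohomology to be
considered is that of
$$\langle K(M\otimes_QN)\rangle=X\otimes_{Q^\en}Q,$$
with $X$ as in (\ref{eq:free}). Let $\partial$ be a $k[\lambda]$-linear
derivation of $Q[\lambda]$. Choose a basis of the free $Q^\en[\lambda]$-module
$X$, homogeneous for the parity, and let $D'$ be obtained by applying
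$\partial\otimes1$ to the matrix of $D$. Differentiating
$D^2=\omega\otimes1-1\otimes\omega$ gives
$DD'+D'D=\partial(\omega)\otimes1$. So, $\partial(\omega)$ is null-homotopic on
$X\otimes_{Q^\en}Q$. We conclude with (\ref{eq:dw}) and (\ref{eq:dws}).
\end{proof}

\subsubsection{Evaluation}
Take for $(x_i)$ an orthogonal basis. On $\langle K\rangle$, we have
$D=\sum_i(\partial\omega/\partial x_i)e_i$, and the partial derivatives form a
regular sequence by (\ref{eq:dw}). Consequently,
$$H(P)\simeq P[\lambda]/(x^q-\lambda x)_{x\in U}.$$
View $k[\lambda]$ as a $P[\lambda]$-module on which $U$ acts by $0$. There is
a $P[\lambda]$-linear surjection $\ev:H(P)\to k[\lambda]$, and it is unique up
to a factor in $k^\times$.

\begin{lemma}
\label{le:ev}
If $M$ is proper and $f:M\to P$ is a morphism of bimodules, then
$\ev\circ H(f)=0$.
\end{lemma}

\begin{proof}
Write $M=\theta_sN$. By Lemma \ref{le:kill}(2), $h_s$ kills the
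$P[\lambda]$-module $H(M)$. On $k[\lambda]$, it acts as $-\lambda$, which is
injective.
\end{proof}

\subsection{The invariant}
Choose a word for $b\in B_S$ and apply $H$ to the terms of $F_b$. We put
$$\CH(b)=\CH_U(b)=H^{l(b)}\bigl(H(F_b)\bigr).$$
Extend $\ev$ by $0$ on the proper summands of $F_b$. By Lemma \ref{le:ev}, it
vanishes on boundaries, so it gives a $P[\lambda]$-linear map
$\ev:\CH(b)\to k[\lambda]$.

\begin{lemma}
\label{le:word}
The $P[\lambda]$-module $\CH(b)$ and the map $\ev$ do not depend on the word,
up to isomorphism and up to a factor in $k^\times$.
\end{lemma}

\begin{proof}
Let $f$ and $g$ be mutually inverse homotopy equivalences between the complexes
of two words for $b$. Their components between the summands $P$ are
multiplications by elements $f_0$ and $g_0$ of $P$. By Lemma \ref{le:ev}, we
have $\ev\circ H(f)=f_0(0)\ev$, where $f_0(0)$ is the constant term of $f_0$.
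As $gf$ is homotopic to the identity, $g_0f_0-1$ is a sum of endomorphisms of
$P$ that factor through proper bimodules. Its constant term vanishes by the
same lemma, hence $f_0(0)\ne0$.
\end{proof}

We can now define
$$\nu(b)=\min_{\xi\in\CH(b)}\val\ev(\xi)\in\BN\cup\{\infty\}.$$
The use of divisibility to measure the genus follows the approach to
Rasmussen's invariant in \cite{Sa}. It is clear that $\nu(1)=0$. Lemma
\ref{le:trace} provides an isomorphism of complexes
$H(F_bF_c)\simeq H(F_cF_b)$. It respects the decompositions into Bott--Samelson
bimodules and it is $P[\lambda]$-linear on the summand $H(P)$, so it preserves
$\ev$ up to $k^\times$. Thus, $\nu(bc)=\nu(cb)$.

\subsection{Parabolic subgroups}
As for Hochschild homology \cite{Rou2}, variables fixed by $W_I$ split off.

\begin{lemma}
\label{le:Kunneth}
Let $I\subset S$ and assume $U=U_0\perp kz$, with $\alpha_s\in U_0$ for all
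$s\in I$. Given $b\in B_I$, there is an isomorphism of $P[\lambda]$-modules
$$\CH_U(b)\simeq\CH_{U_0}(b)\otimes_{k[\lambda]}
k[\lambda,z]/(z^q-\lambda z),$$
under which $\ev(\sum_{j<q}\xi_jz^j)=\ev(\xi_0)$.
\end{lemma}

\begin{proof}
Use a word in the generators of $B_I$. The complex $F_b$ is the tensor product
of the corresponding complex for $U_0$ with the regular bimodule $k[z]$. Take
for $K$ the tensor product of Koszul factorizations $K_0$ for $U_0$ and $K_z$
for $kz$. The complex $\langle K_z\rangle$ consists of two copies of
$k[\lambda,z]$, with differential a non-zero multiple of $z^q-\lambda z$. Its
projection to $k[\lambda,z]/(z^q-\lambda z)$ is a homotopy equivalence over
$k[\lambda]$, since that quotient is free over $k[\lambda]$. The lemma follows.
\end{proof}

In particular, $\nu$ is unchanged when a quadratic space is added orthogonally
to $U$. Let $U_1$ and $U_2$ be two realizations of $(W,S)$. By Witt's extension
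theorem, there is an isometry of $U_1\perp U_2$ that carries the copy of $V_k$
in $U_1$ to the copy in $U_2$, compatibly with the $\alpha_s$. So, $\nu$ does
not depend on the realization. Since a realization of $(W,S)$ is also one of
$(W_I,I)$, this proves (2) in Theorem \ref{th:main}.

The next proposition is the source of the term $d_k$.

\begin{prop}
\label{pr:divisible}
Let $b\in B_I$ and let $y_1,\ldots,y_d\in U$ be linearly independent modulo
$\bigoplus_{s\in I}k\alpha_s$. If $\xi\in\CH_U(b)$ is killed by
$y_1,\ldots,y_d$, then
$$\val\ev(\xi)\ge\nu(b)+d.$$
\end{prop}

\begin{proof}
We can assume $S=I$. We proceed by induction on $d$, for all realizations at
once. There is nothing to prove for $d=0$. Let $d>0$ and $y=y_d$. There is
$z\in U$ orthogonal to the $\alpha_s$ and to $y_1,\ldots,y_{d-1}$, with
$(z,y)\ne0$. If $(z,z)=0$, we replace $U$ by $U\perp kt$ with $(t,t)=1$, the
vector $z$ by $z+t$, and $\xi$ by $\xi\otimes1$. By Lemma \ref{le:Kunneth},
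this affects neither the hypotheses nor $\ev(\xi)$. So, we can assume
$(z,z)\ne0$.

Let $U_0=z^\perp$. It contains the $\alpha_s$ and $y_1,\ldots,y_{d-1}$, and we
have $y\in az+U_0$ with $a\ne0$. Lemma \ref{le:Kunneth} and a triangular change
of basis give
$$\CH_U(b)=\bigoplus_{j=0}^{q-1}y^j\,\CH_{U_0}(b),$$
where each $y^j$ is injective on $\CH_{U_0}(b)$. Write $\xi=\sum y^j\xi_j$
accordingly. By Lemma \ref{le:kill}(1), we have $y^q=\lambda y$ on $\CH_U(b)$,
hence
$$0=y\xi=y(\xi_0+\lambda\xi_{q-1})+\sum_{j=1}^{q-2}y^{j+1}\xi_j.$$
We deduce that $\xi=(y^{q-1}-\lambda)\xi_{q-1}$, so
$\ev(\xi)=-\lambda\ev(\xi_{q-1})$. The elements $y_1,\ldots,y_{d-1}$ preserve
the direct sum, hence they kill $\xi_{q-1}$. The induction hypothesis applies
to $\xi_{q-1}\in\CH_{U_0}(b)$.
\end{proof}

\subsection{Bands}
\begin{prop}
\label{pr:band}
Let $c\in B_S$ and let $r$ be a band. There are $P[\lambda]$-linear maps
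$$\phi_+:\CH(c)\to\CH(rc)\quad\text{and}\quad\phi_-:\CH(c)\to\CH(r^{-1}c)$$
whose images are killed by $\alpha_r$ and such that, up to factors in
$k^\times$,
$$\ev\circ\phi_+=\ev\quad\text{and}\quad\ev\circ\phi_-=\lambda\ev.$$
\end{prop}

\begin{proof}
Write $r=\gamma\sigma_s\gamma^{-1}$ and put $F=F_\gamma$ and
$G=F_{\gamma^{-1}c}$. By Lemma \ref{le:word}, we can compute $\CH(c)$ with $FG$
and $\CH(r^{\pm1}c)$ with $FF_s^{\pm1}G$. Let $\alpha$ be the action of
$\alpha_s$ in the middle of $FG$. By (\ref{eq:slide}), it induces on $\CH(c)$
the multiplication by $\alpha_r$. So, the condition on the images amounts to
$\phi_\pm\alpha=0$.

Let $\phi_+$ be induced by the inclusion $P[-1]\to F_s$. It identifies the
summands $P$ of $FG$ and $FF_sG$, so it preserves $\ev$. The product of the
inclusion with $\alpha_s$ is null-homotopic, since $\mu\eta=2\alpha_s$. Hence,
$\phi_+\alpha=0$.

The complex $H(FF_s^{-1}G)$ is, up to the usual signs, the cone of the map
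$H(\eta):H(FG)\to H(F\theta_sG)$. Let $h$ be the endomorphism of $H(FG)$ given
by the action of $h_s$ in the middle. We have $H(\eta)h=0$, by Lemma
\ref{le:kill}(2). Therefore, $(h,0)$ is a morphism of complexes from
$H(FG)[1]$ to the cone. Let $\phi_-$ be the induced map. On the summand $H(P)$,
it is the multiplication by $h_s$, so $\ev\circ\phi_-=\pm\lambda\ev$. Finally,
$h_s\alpha_s=\alpha_s^q-\lambda\alpha_s$, and Lemma \ref{le:kill}(1) shows that
$\phi_-\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have already established (1) and (2). Starting from $\CH(1)$ and applying
Proposition \ref{pr:band} to the letters of a word, we see that $\nu$ takes
finite values.

Let $b=r_1^{\eps_1}\cdots r_p^{\eps_p}c$ be as in (3), and let $\xi\in\CH(c)$
with $\val\ev(\xi)=\nu(c)$. Apply to $\xi$ the maps of Proposition
\ref{pr:band} for $r_p^{\eps_p},\ldots,r_1^{\eps_1}$ in turn. We obtain
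$\xi'\in\CH(b)$ with $\val\ev(\xi')=\nu(c)+n_-$. All the maps are
$P[\lambda]$-linear, so $\xi'$ is killed by every $\alpha_{r_i}$. Among these
roots, $d_k$ are linearly independent modulo $\bigoplus_{s\in I}k\alpha_s$.
Proposition \ref{pr:divisible} gives $\nu(c)+n_-\ge\nu(b)+d_k$.
\end{proof}

\begin{rem}
For classical braids, Orevkov \cite{Or1} has proved, using pseudo-holomorphic
curves, that $b\in B_{S\setminus s}$ is quasipositive as soon as $b\sigma_s$
is. We do not know whether this holds for all Artin groups: under that
hypothesis, Proposition \ref{pr:Rasmussen} shows only that $\nu(b)=0$. We do
not know either how $\nu$ depends on the field $k$.
\end{rem}

\end{document}
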